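\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=black]{hyperref}

\numberwithin{equation}{section}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\title[Widely degenerate orthotropic equations]{Continuity of the flux for fully nonlinear widely degenerate orthotropic equations}
\author{Claude}
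\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Lipschitz solutions to widely degenerate orthotropic equations have a continuous flux in every dimension. Each coordinate direction may lose ellipticity on a whole interval of slopes, the weights may be discontinuous, and the operator may be fully nonlinear and nonconvex. In particular, the optimal flow in the anisotropic model of congested transport is continuous for all $p\ge2$. The proof combines a two-point maximum principle for the Hopf--Lax action, an estimate for small perturbation solutions, and compactness.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the interior regularity of Lipschitz viscosity solutions to
\begin{equation}\label{eq:main}
F\big(\Theta(Du)\,D^2u\,\Theta(Du)\big)=f,\qquad \Theta(q)=\diag\big(\theta_1(q_1),\dots,\theta_n(q_n)\big).
\end{equation}
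Here $F$ is uniformly elliptic, $f$ is bounded, and each weight $\theta_j\ge0$ first decreases and then increases. A weight may have jumps and may vanish on an interval. When $F$ is the trace, \eqref{eq:main} takes the divergence form
\begin{equation}\label{eq:div}
\sum_{j=1}^nD_j\big(a_j(D_ju)\big)=f,\qquad a_j(s)\coloneqq\int_0^s\theta_j(\tau)^2\,d\tau .
\end{equation}
For every $F$ we call $(a_1(D_1u),\dots,a_n(D_nu))$ the \emph{flux} of $u$. The guiding example is
\begin{equation}\label{eq:traffic}
\sum_{j=1}^nD_j\Big((|D_ju|-\delta_j)_+^{p-1}\sgn D_ju\Big)=f,\qquad p\ge2,\quad\delta_j\ge0,
\end{equation}
whose flux is the optimal flow in the model of congested transport studied by Brasco--Carlier \cite{BC13,BC14}.

Our goal is to prove that the flux is continuous. To our knowledge this was open for \eqref{eq:traffic} in every dimension $n\ge3$. There are two main obstacles. First, the equation degenerates as soon as one component of $Du$ lies in the zero set of its weight. Hence a large gradient does not restore ellipticity, and the weak Harnack inequality is not available for the derivatives of $u$. Second, positive thresholds $\delta_j$ destroy both the homogeneity of the equation and the strict convexity of its energy. A blow-up need not be affine, and the solution itself need not be differentiable.

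\subsection{Main results}
The hypotheses \ref{F} and \ref{W} and the notion of solution are given in Section~\ref{sec:pre}. The local theory rests on a model problem, the homogeneous equation in the whole space.

\begin{theorem}[Liouville theorem for the model problem]\label{thm:liouville}
Assume \ref{F} and \ref{W}. If $u$ is a globally Lipschitz viscosity solution to
\begin{equation}\label{eq:model}
F\big(\Theta(Du)\,D^2u\,\Theta(Du)\big)=0\quad\text{in }\R^n,
\end{equation}
then each $a_j(D_ju)$ is constant almost everywhere.
\end{theorem}

The next theorem is our main result.

\begin{theorem}[Continuity of the flux]\label{thm:main}
Assume \ref{F} and \ref{W}. Let $u$ be a viscosity solution to \eqref{eq:main} in $B_1$ with right-hand side bounded by $K$, and suppose that $|D_ju|\le L$ for all $j$, where $L>0$. Then the flux of $u$ has a continuous representative. More precisely,
\[
\osc_{B_r(x_0)}a_j(D_ju)\le\omega(r)\quad\text{for all }x_0\in B_{1/2},\ r\in(0,1/2),\ 1\le j\le n,
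\]
where $\omega(0+)=0$ and $\omega$ depends only on $n$, $\lambda$, $\Lambda$, $\theta$, $K$, and $L$. The same $\omega$ works for all $\theta$ in a family of weights that satisfy \ref{W} and that is compact under uniform convergence on $[-2L,2L]$.
\end{theorem}

If every $\theta_j$ has at most one zero, it follows that $u\in C^1(B_1)$. For power weights the uniformity in $\theta$ gives more.

\begin{theorem}[H\"older gradient estimates for power weights]\label{thm:holder}
Let $\theta_j(s)=|s|^{\gamma_j/2}$ with arbitrary $\gamma_1,\dots,\gamma_n\ge0$, and let $u$ be as in Theorem~\ref{thm:main}. Then
\[
|Du(x)-Du(y)|\le C|x-y|^\alpha\quad\text{for all }x,y\in B_{1/2},
\]
where $\alpha\in(0,1)$ depends only on $n$, $\lambda$, $\Lambda$, and the $\gamma_j$, and $C$ depends also on $K$ and $L$.
\end{theorem}

Together with known Lipschitz estimates, these theorems apply to weak solutions.

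\begin{corollary}\label{cor:weak}
Let $\Omega\subset\R^n$ be open, with $n\ge2$.
\begin{enumerate}[label=(\roman*)]
\item Let $p\ge2$, $\delta_j\ge0$, and let $f$ be locally Lipschitz. If $u\in W^{1,p}_{\rm loc}(\Omega)$ is a weak solution to \eqref{eq:traffic}, then $(|D_ju|-\delta_j)_+\sgn D_ju$ is continuous in $\Omega$ for every $j$.
\item Let $p_1,\dots,p_n\ge2$ be arbitrary. Every locally bounded local minimizer of
\begin{equation}\label{eq:GM}
\sum_{j=1}^n\frac1{p_j}\int|D_ju|^{p_j}\,dx
\end{equation}
belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$ for some $\alpha\in(0,1)$ depending only on $n$ and the $p_j$.
\end{enumerate}
\end{corollary}

In (i) the flux cannot be replaced by the gradient, because every function with $|D_ju|\le\delta_j$ for all $j$ solves \eqref{eq:traffic} with $f=0$. The endpoint $p=2$, at which the weights $\theta_j=\mathbf 1_{\{|s|>\delta_j\}}$ are discontinuous, is included. In (ii) boundedness cannot be dropped, by the example of Giaquinta \cite{Gia87}. Our method needs locally bounded weights, so it does not cover the singular range $p<2$. The modulus $\omega$ is obtained by compactness and is not explicit.

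\subsection{Related works}
For the isotropic degeneracy $|Du|^\gamma F(D^2u)$, H\"older gradient estimates are due to Imbert--Silvestre \cite{IS13}. Parabolic versions were proved by Imbert--Jin--Silvestre \cite{IJS19} for quasilinear operators and by Lee--Lee--Yun \cite{LLY24} for convex operators. Their boundary counterparts are in Lee--Lian--Yun--Zhang \cite{LLYZ25} and Yun \cite{Yun25}. In all these works ellipticity fails only at $Du=0$.

In the isotropic model of congested transport the degeneracy set is a ball. Continuity of the flux was shown there by Santambrogio--Vespri \cite{SV10} in the plane and by Colombo--Figalli \cite{CF14} in all dimensions. These results control the gradient outside the convex hull of the degeneracy set, which for \eqref{eq:traffic} with positive thresholds is all of $\R^n$. Nonconvex degeneracy sets have been treated mainly in the plane; see De Silva--Savin \cite{DS10} and the recent papers \cite{Lac26,LT26}. In higher dimensions Mooney \cite{Moo20} proved $C^1$-regularity when the degeneracy set is finite and planar. He also constructed a Lipschitz minimizer of a strictly convex functional in $\R^4$ that is not $C^1$, so some structure is necessary.

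For orthotropic equations, Lipschitz estimates are known in all dimensions. They were proved by Bousquet--Brasco--Leone--Verde \cite{BBLV18} for \eqref{eq:traffic}, by Bousquet--Brasco \cite{BB20} for \eqref{eq:GM}, and by Birindelli--Demengel \cite{BD16} for fully nonlinear operators with equal power weights. The published results on continuity of the gradient or of the flux that we know are two-dimensional. We mention Bousquet--Brasco \cite{BB18} for equal exponents, Lindqvist--Ricciotti \cite{LR18} for different exponents, and Lledos \cite{Lle} for the flux of very degenerate equations.

\subsection{Strategy of the proof}
We use the scheme of \cite{Yun25}, which goes back to \cite{IJS19}. Either a bound on the gradient improves in a smaller ball, or the solution is close to one with nondegenerate slope and a small perturbation theorem applies. Compactness then reduces the general equation to a model problem. In those papers both alternatives rely on uniform ellipticity away from $Du=0$. We replace it as follows.

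\begin{enumerate}[label=(\roman*)]
\item \textbf{A Hamiltonian adapted to the weights.}
We measure the gradient by a convex function $H(q)=\sum_jH_j(q_j)$ with $|H_j'|\le C\theta_j$ and $|d\theta_j|\le C\,dH_j'$. The first inequality makes the equation elliptic in the direction $DH(Du)$. The second absorbs the variation of the weights. We then run the Ishii--Lions method \cite{IL90} with the Hopf--Lax action of $H$ as penalization. This use of the Hopf--Lax formula is suggested by the convexity criterion of Armstrong--Crandall--Julin--Smart \cite{ACJS11}.

\item \textbf{Improvement of the gradient bound.}
The supremum of $H(Du)$ drops unless it is almost attained along a long segment that ends near the center. To allow jumps in the weights, we make the regularization scale of $H$ one of the variables in the maximum principle.

\item \textbf{Blow-down analysis.}
Long extremal segments force a blow-down to be linear on a coordinate subspace. This step adapts an argument of Crandall--Evans \cite{CE01} for infinity harmonic functions. Varying $H$ and inducting on the dimension, we find that blow-downs have constant flux.

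\item \textbf{Small perturbation solutions.}
In the spirit of Savin \cite{Sav07}, uniform closeness implies a pointwise bound for $D_ju$. We need nondegeneracy only in the single direction $e_j$. For power weights, an intrinsic iteration as in \cite{Yun25}, now in anisotropic boxes, turns continuity into H\"older continuity.
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:pre} contains the hypotheses, the notion of solution, and the construction of the Hamiltonians. In Section~\ref{sec:small} we prove the two-point inequality and the estimate for small perturbation solutions. Section~\ref{sec:model} treats the model problem and proves Theorem~\ref{thm:liouville}. The remaining results are proved in Section~\ref{sec:general}.

\section{Preliminaries}\label{sec:pre}

\begin{notation}
We use the following conventions.
\begin{itemize}
\item $\mathcal S^n$ is the space of symmetric $n\times n$ matrices, and $|z|_1=\sum_j|z_j|$.
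\item For $N\subset\{1,\dots,n\}$, $\R^N$ is the span of $\{e_j:j\in N\}$.
\item Inequalities and oscillations involving derivatives of Lipschitz functions are understood almost everywhere.
\item A Lipschitz function $v$ is \emph{normalized} if $|D_jv|\le1$ for all $j$.
\item $H^*$ is the Legendre transform of a convex function $H$, and $\partial H$ is its subdifferential.
\end{itemize}
\end{notation}

\subsection{Structural hypotheses on $F$ and $\theta$}
Fix $0<\lambda\le\Lambda$, and let $\mathcal M^+(X)$ and $\mathcal M^-(X)$ be the supremum and the infimum of $\tr(AX)$ over $\lambda I\le A\le\Lambda I$.
\begin{enumerate}[label=\textnormal{(F)}]
\item\label{F} $F(0)=0$ and $\mathcal M^-(X-Y)\le F(X)-F(Y)\le\mathcal M^+(X-Y)$ for all $X,Y\in\mathcal S^n$.
\end{enumerate}
\begin{enumerate}[label=\textnormal{(W)}]
\item\label{W} Each $\theta_j:\R\to[0,\infty)$ is locally bounded and lower semicontinuous, and its sublevel sets are intervals.
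\end{enumerate}
Both hypotheses are in force throughout.

\subsection{Viscosity solutions}
Let
\[
\overline F(q,X)=\limsup_{q'\to q}F\big(\Theta(q')X\Theta(q')\big),\qquad
\underline F(q,X)=\liminf_{q'\to q}F\big(\Theta(q')X\Theta(q')\big),
\]
where $q'=q$ is allowed. These functions are upper and lower semicontinuous, respectively.

\begin{definition}
Let $K\ge0$. A continuous function $u$ is a \emph{viscosity solution to \eqref{eq:main} with right-hand side bounded by $K$} if
\begin{itemize}
\item $\overline F(D\varphi,D^2\varphi)\ge-K$ at every point where $\varphi\in C^2$ touches $u$ from above;
\item $\underline F(D\varphi,D^2\varphi)\le K$ at every point where $\varphi\in C^2$ touches $u$ from below.
\end{itemize}
We then write $u\in\V(F,\theta,K)$. Solutions to \eqref{eq:model} are the case $K=0$.
\end{definition}

If $\theta$ and $f$ are continuous, every viscosity solution in the usual sense belongs to $\V(F,\theta,\|f\|_\infty)$. By semicontinuity the two inequalities extend to limiting semijets. The standard stability argument \cite[Section 6]{CIL92} shows that the class is closed under locally uniform convergence of $u$, $F$, and $\theta$ and convergence of $K$. Moreover, the operators satisfying \ref{F} form a compact set under locally uniform convergence.

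\begin{remark}\label{rmk:scaling}
Let $u\in\V(F,\theta,K)$ and $r,L>0$. Each function below is a solution for some operator that satisfies \ref{F} with the same $\lambda$ and $\Lambda$:
\begin{itemize}
\item $(u(x_0+rx)-u(x_0))/r$, with weights $\theta_j$ and bound $rK$;
\item $-u(-x)$, with weights $\theta_j$ and bound $K$;
\item $-u$, with weights $\theta_j(-s)$ and bound $K$;
\item $u/L$, with weights $\theta_j(Ls)$ and bound $K/L$.
\end{itemize}
\end{remark}

\begin{lemma}\label{lem:weak}
A locally Lipschitz weak solution to \eqref{eq:div} with $|f|\le K$ belongs to $\V(\tr,\theta,K)$.
\end{lemma}

\begin{proof}
Suppose that $\varphi$ touches $u$ from above at $x_0$ and that $\overline F(D\varphi,D^2\varphi)<-K$ there. We may assume that the contact is strict. Write $a(q)=(a_j(q_j))_j$. By the chain rule,
\[
\operatorname{div}a(D\varphi)=\sum_j\theta_j(D_j\varphi)^2D_{jj}\varphi<-K
\]
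almost everywhere in a small ball about $x_0$. For small $\varepsilon>0$, the function $\psi=(u-\varphi+\varepsilon)_+$ has compact support in this ball and is not zero. Since each $a_j$ is nondecreasing,
\[
0\le\int\big(a(Du)-a(D\varphi)\big)\cdot D\psi=\int\big(\operatorname{div}a(D\varphi)-f\big)\psi<0,
\]
a contradiction. Contact from below is symmetric.
\end{proof}

By Remark~\ref{rmk:scaling} it suffices to study normalized solutions. A test function touching such a solution has gradient in $[-1,1]^n$, so the values of $\theta_j$ outside $[-2,2]$ play no role. When dealing with normalized solutions we therefore assume, for some $\Lambda_0\ge1$, that
\begin{equation}\label{eq:normal}
\theta_j\le\Lambda_0\ \text{ in }\R,\qquad\theta_j=\Lambda_0\ \text{ outside }[-2,2].
\end{equation}

\subsection{Hamiltonians and their regularization}
Let $c_j\in[-2,2]$ be a minimum point of $\theta_j$. By \ref{W}, $\theta_j$ is nonincreasing on $(-\infty,c_j]$ and nondecreasing on $[c_j,\infty)$. Define
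\[
b_j(s)=\sgn(s-c_j)\big(\theta_j(s)-\theta_j(c_j)\big)+\int_{c_j}^s\theta_j,\qquad
\beta_j(s)=\int_{c_j}^sb_j,\qquad I_j=\{\theta_j=0\}\cup\{c_j\}.
\]
Then $I_j$ is a compact interval, possibly a point. The function $b_j$ is nondecreasing and satisfies
\begin{align}
&|\theta_j(s)-\theta_j(s')|\le|b_j(s)-b_j(s')|\le\Lambda_0(2+|s-s'|),\label{eq:b1}\\
&|b_j(s)|\le(1+|s-c_j|)\,\theta_j(s)\le5\theta_j(s)\quad\text{for }|s|\le2.\label{eq:b2}
\end{align}
Moreover, $b_j$ vanishes exactly on $I_j$, is strictly increasing on each side of $I_j$, and tends to $\pm\infty$ at $\pm\infty$. Thus $\beta_j\ge0$ is convex and superlinear and vanishes exactly on $I_j$, and
\begin{equation}\label{eq:faces}
\text{for each }\nu\in\R,\text{ the set }\{s:\nu\in\partial\beta_j(s)\}\text{ is }I_j\text{ or a single point.}
\end{equation}
Likewise, every level set of $a_j$ is $I_j$ or a single point.

A \emph{Hamiltonian} is a function of the form
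\begin{equation}\label{eq:H}
H(q)=\sum_jH_j(q_j),\qquad H_j(s)=t_j\beta_j(s)+\epsilon_js,\qquad 0<t_j\le1,\quad\epsilon_j\in\{0,1\}.
\end{equation}
We write $H_j'=t_jb_j+\epsilon_j$. If $H(Dv)\le m$ in a convex open set, then Fenchel's inequality gives, in that set,
\begin{equation}\label{eq:HL}
v(x)-v(y)\le hH^*\Big(\frac{x-y}h\Big)+mh\quad\text{for all }h>0.
\end{equation}
There is a converse. Suppose that $v$ is differentiable at $x$, and that \eqref{eq:HL} holds for all small $h$ and all $y$ near $x$. Taking $y=x-h\nu$ with $\nu\in\partial H(Dv(x))$ and letting $h\to0$, we find $H(Dv(x))\le m$. Testing the Legendre transform with $q_j=2\sgn z_j$ also gives
\begin{equation}\label{eq:coercive}
hH^*(z/h)\ge2|z|_1-C(n,\Lambda_0)\,h.
\end{equation}

We regularize $H_j$ with the logistic kernel:
\[
G_j(s,\mu)=\int_\R H_j(s-\mu\tau)\phi(\tau)\,d\tau,\qquad\phi=\Phi'=\Phi(1-\Phi),\qquad\Phi(\tau)=\frac1{1+e^{-\tau}}.
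\]
The function $G_j$ is smooth for $\mu>0$. The exponential tails of $\phi$ are what make (iii) below true.

\begin{lemma}\label{lem:reg}
There is $C_0\ge1$, depending only on $n$ and $\Lambda_0$, such that $G=G_j$ has the following properties for $s\in\R$ and $0<\mu\le1$.
\begin{enumerate}[label=(\roman*)]
\item $G_{ss}>0$, $G_{s\mu}^2\le G_{ss}G_{\mu\mu}$, $G_\mu\ge0$, and $G_\mu+\mu(G_{ss}+|G_{s\mu}|+G_{\mu\mu})\le C_0/n$.
\item $0\le G-H_j\le C_0\mu/n$.
\item If $|s'-s|\le R\mu$, then $|H_j'(s')-G_s(s,\mu)|\le(1+e^R)\,\mu G_{ss}(s,\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\tau=(s-r)/\mu$ we have
\[
\mu\,(G_{ss},\,G_{s\mu},\,G_{\mu\mu})=\int_\R(1,\,-\tau,\,\tau^2)\,\phi(\tau)\,dH_j'(r).
\]
Also, since $\phi$ is even,
\[
G_\mu=\int_\R\tau\big(H_j'(s)-H_j'(s-\mu\tau)\big)\phi(\tau)\,d\tau .
\]
The measure $dH_j'$ is nonnegative and nonzero. By \eqref{eq:b1} its mass on any interval of length at most one is at most $3\Lambda_0$. This and the Cauchy--Schwarz inequality give (i). Integrating $G_\mu$ in $\mu$ gives (ii).

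For (iii), Fubini's theorem yields
\[
G_s(s,\mu)-H_j'(s')=\int_\R\big(\Phi(\tau)-\chi(r)\big)\,dH_j'(r),
\]
where $\chi=1$ for $r<s'$, $\chi=0$ for $r>s'$, and $0\le\chi(s')\le1$. If $r\le s'$, then $\tau\ge-R$, and so $1-\Phi=\phi/\Phi\le(1+e^R)\phi$. If $r\ge s'$, then $\tau\le R$, and so $\Phi\le(1+e^R)\phi$. Hence $|\Phi-\chi|\le(1+e^R)\phi$, which proves (iii).
\end{proof}

For $z\in\R^n$ and $h,\kappa\in(0,1]$, the \emph{regularized action} is
\[
S(z,h,\kappa)=\sup_{q\in\R^n}\Big\{q\cdot z-h\sum_jG_j(q_j,\kappa\sqrt h)\Big\}.
\]
Each $G_j(\cdot,\mu)$ is superlinear with positive second derivative, so $S$ is smooth. By Lemma~\ref{lem:reg}(ii),
\begin{equation}\label{eq:S}
hH^*(z/h)-C_0\kappa h^{3/2}\le S(z,h,\kappa)\le hH^*(z/h).
\end{equation}

\subsection{Known results}
The first result is \cite[Theorem 3.2]{CIL92}, applied to $u(x)$, $-u(y)$, and the zero function of $\zeta$.

\begin{lemma}[Jensen--Ishii lemma]\label{lem:JI}
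Let $u$ be continuous and let $\varphi$ be of class $C^2$. Suppose that $u(x)-u(y)-\varphi(x,y,\zeta)$ has a local maximum at a point $(x,y,\zeta)$, where $\zeta\in\R^k$. Then for every $\varepsilon>0$ there are $X,Y\in\mathcal S^n$ with
\[
(D_x\varphi,X)\in\overline J^{2,+}u(x),\qquad(-D_y\varphi,Y)\in\overline J^{2,-}u(y),
\]
and
\[
X\dot x\cdot\dot x-Y\dot y\cdot\dot y\le D^2\varphi[V,V]+\varepsilon|V|^2\quad\text{for all }V=(\dot x,\dot y,\dot\zeta).
\]
\end{lemma}

The second result is used only for Corollary~\ref{cor:weak}.

\begin{theorem}[Lipschitz regularity]\label{thm:lip}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \textnormal{\cite{BBLV18}} If $p\ge2$, $\delta_j\ge0$, and $f$ is locally Lipschitz, then every weak solution $u\in W^{1,p}_{\rm loc}$ to \eqref{eq:traffic} is locally Lipschitz.
\item \textnormal{\cite{BB20}} If $p_j\ge2$ for all $j$, then every locally bounded local minimizer of \eqref{eq:GM} is locally Lipschitz.
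\end{enumerate}
\end{theorem}

\section{Regularity of small perturbation solutions}\label{sec:small}
The aim of this section is the following one-sided estimate. It requires no ellipticity in the directions other than $e_j$.

\begin{theorem}[Small perturbation solutions]\label{thm:small}
For every $\varepsilon\in(0,1)$ there is $\eta>0$, depending only on $n$, $\lambda$, $\Lambda$, $\Lambda_0$, and $\varepsilon$, with the following property. Let $u\in\V(F,\theta,1)$ and $v$ be normalized functions in $B_2$. Suppose that, for some $j$ and $s_0\in\R$,
\[
\theta_j\ge\varepsilon\ \text{ on }[s_0-3\varepsilon,s_0+3\varepsilon],\qquad D_jv\le s_0-3\varepsilon,\qquad\|u-v\|_{L^\infty(B_2)}\le\eta .
\]
Then $D_ju\le s_0$ in $B_1$.
\end{theorem}

\subsection{A two-point inequality}
Given a Hamiltonian $H$, a number $m$, a convex function $g\in C^2(0,\infty)$, and $\ell\in C^2(\R^n)$, we set
\begin{equation}\label{eq:Psi}
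\Psi(x,y,h,\kappa)=u(x)-u(y)-S(x-y,h,\kappa)-mh+\kappa\big(g(h)-\ell(x)\big).
\end{equation}

\begin{lemma}\label{lem:two}
Let $u\in\V(F,\theta,K)$ be normalized and let $\kappa\in(0,1]$. Suppose that $\Psi(\cdot,\cdot,\cdot,\kappa)$ has an interior local maximum at $(x,y,h)$, with $0<h<1$. Put
\[
\mu=\kappa\sqrt h,\qquad q=D_zS(x-y,h,\kappa),\qquad\E=\kappa h^{-1/2}+\kappa\|D^2\ell(x)\|+K .
\]
Then $q\in[-1,1]^n$ and
\begin{equation}\label{eq:level}
|H(q)-m+\kappa g'(h)|\le2C_0\mu .
\end{equation}
Assume in addition that, for some $R\ge1$,
\begin{equation}\label{eq:hyp}
|D\ell(x)|\le R\sqrt h,\qquad|H_j'(s)|\le R\,\theta_j(s)\quad\text{whenever }|s-q_j|\le\mu,\ 1\le j\le n .
\end{equation}
Then the following hold, with $C$ depending only on $n$, $\lambda$, $\Lambda$, $\Lambda_0$, $R$, and $\min_jt_j$.
\begin{enumerate}[label=(\roman*)]
\item $\kappa g''(h)\le C\E$.
\item Suppose that $\kappa<1$ and $g'(h)\ge8C_0$. If $\Psi-\Gamma(\kappa)$ has a local maximum at $(x,y,h,\kappa)$ in all four variables, where $\Gamma\in C^2$ and $\Gamma''>0$, then $1/\Gamma''(\kappa)\le C\E$.
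\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Psi=u(x)-u(y)-\varphi$; in case (ii) we add $\Gamma(\kappa)$ to $\varphi$. Then $-D_y\varphi=q$ and $D_x\varphi=q+\kappa D\ell(x)$. As a function of $y$, $-\varphi$ touches $u$ from below up to a constant, so $q\in[-1,1]^n$. Below, $G$ stands for $G_j$ and its derivatives are evaluated at $(q_j,\mu)$. We have
\[
S_h=-\sum_j\Big(G+\frac\mu2G_\mu\Big).
\]
Hence \eqref{eq:level} follows from $\varphi_h=0$ and Lemma~\ref{lem:reg}.

\smallskip
\noindent(\textbf{Step 1}: Second derivatives of the action.)
With $z=x-y$, the maximizer $q$ is determined by
\begin{equation}\label{eq:zq}
z_j=hG_s(q_j,\mu).
\end{equation}
Differentiating twice in a direction $(\dot z,\dot h)$, with $\kappa$ fixed, we get
\[
\ddot S=\sum_j\bigg[\frac{\big(\dot z_j-G_s\dot h-\frac\mu2G_{s\mu}\dot h\big)^2}{hG_{ss}}-\Big(\frac{3\mu}{4h}G_\mu+\frac{\mu^2}{4h}G_{\mu\mu}\Big)\dot h^2\bigg].
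\]
Set $d_j=\mu G_{ss}\in(0,C_0]$. Lemma~\ref{lem:reg}(i) gives
\begin{equation}\label{eq:Sdd}
\ddot S\le\frac\mu h\bigg(2\sum_j\frac{(\dot z_j-G_s\dot h)^2}{d_j}+C_0\dot h^2\bigg).
\end{equation}
In the same way,
\begin{equation}\label{eq:Sk}
S_\kappa=-h^{3/2}\sum_jG_\mu,\qquad S_{\kappa\kappa}=h^2\sum_j\Big(\frac{G_{s\mu}^2}{G_{ss}}-G_{\mu\mu}\Big)\le0 .
\end{equation}

\smallskip
\noindent(\textbf{Step 2}: Use of the equation.)
Let $X,Y$ be given by Lemma~\ref{lem:JI}, with $\zeta=h$ in case (i) and $\zeta=(h,\kappa)$ in case (ii). All vectors $V$ used below are bounded independently of $\varepsilon$, and $o(1)$ refers to $\varepsilon\to0$. By the definition of $\overline F$ and $\underline F$, there are points $q^1,q^2$ with
\[
|q^1-q|\le(R+1)\mu,\qquad|q^2-q|\le\mu,
\]
such that the matrices $\Theta_i=\Theta(q^i)$ satisfy
\[
F(\Theta_1X\Theta_1)\ge-K-\varepsilon,\qquad F(\Theta_2Y\Theta_2)\le K+\varepsilon .
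\]
Thus $Z\coloneqq\Theta_1X\Theta_1-\Theta_2Y\Theta_2$ satisfies $\mathcal M^+(Z)\ge-2K-2\varepsilon$. By Lemma~\ref{lem:reg}(iii) and \eqref{eq:b1},
\begin{equation}\label{eq:osc}
|H_j'(q_j^2)-G_s|\le4d_j,\qquad|\theta_j(q^1_j)-\theta_j(q_j^2)|\le Cd_j .
\end{equation}

For $e\in\R^n$ take $(\dot x,\dot y,\dot h)=(\Theta_1e,\Theta_2e,0)$. Then $|\dot z_j|\le Cd_j|e|$. Since $\mu/h=\kappa h^{-1/2}$, \eqref{eq:Sdd} gives
\begin{equation}\label{eq:sync}
D^2\varphi[V,V]\le C\E|e|^2 .
\end{equation}
Therefore $Z\le(C\E+o(1))I$. Together with the lower bound on $\mathcal M^+(Z)$, this implies
\begin{equation}\label{eq:Z}
\|Z\|\le C\E+o(1).
\end{equation}

\smallskip
\noindent(\textbf{Step 3}: Proof of (i).)
By \eqref{eq:hyp} there is $\xi\in[-R,R]^n$ with $\theta_j(q_j^2)\xi_j=H_j'(q_j^2)$ for all $j$. Consider the two vectors
\[
V_+=(\Theta_1\xi,\Theta_2\xi,0),\qquad V_-=(\Theta_1\xi,-\Theta_2\xi,2).
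\]
For both of them, $X\dot x\cdot\dot x-Y\dot y\cdot\dot y=Z\xi\cdot\xi$. For $V_-$, \eqref{eq:osc} gives
\[
|\dot z_j-G_s\dot h|=\big|\big(\theta_j(q_j^1)-\theta_j(q_j^2)\big)\xi_j+2\big(H_j'(q_j^2)-G_s\big)\big|\le Cd_j .
\]
By \eqref{eq:Sdd},
\begin{equation}\label{eq:refl}
D^2\varphi[V_-,V_-]\le C\E-4\kappa g''(h).
\end{equation}
Combining this with Lemma~\ref{lem:JI} and \eqref{eq:Z}, and letting $\varepsilon\to0$, proves (i).

\smallskip
\noindent(\textbf{Step 4}: Proof of (ii).)
We differentiate $\varphi_\kappa=S_\kappa-g+\ell+\Gamma'$ along $W=V_--V_+$. For this vector,
\[
\dot x=0,\qquad\dot z_j=2H_j'(q_j^2),\qquad\dot h=2,\qquad\dot\mu=\mu/h .
\]
From \eqref{eq:zq} we get
\[
hG_{ss}\dot q_j=2\big(H_j'(q_j^2)-G_s\big)-\mu G_{s\mu}.
\]
By the first bound in \eqref{eq:osc} and Lemma~\ref{lem:reg}(i), it follows that $|G_{s\mu}h\dot q_j|\le8\mu|G_{s\mu}|+\mu G_{\mu\mu}$. Hence \eqref{eq:Sk} yields
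\[
|\partial_WS_\kappa|=\sqrt h\,\Big|\sum_j\big(3G_\mu+G_{s\mu}h\dot q_j+\mu G_{\mu\mu}\big)\Big|\le8C_0 .
\]
Note that this bound does not involve $R$. Since $g'(h)\ge8C_0$, we obtain
\[
|\partial_W\varphi_\kappa|\ge2g'(h)-8C_0\ge1.
\]
So $|\partial_{V}\varphi_\kappa|\ge1/2$ for at least one $V\in\{V_+,V_-\}$.

Append to this $V$ a component $\dot\kappa$ with $|\dot\kappa|=1/(2\Gamma'')$ and with sign opposite to that of $\partial_V\varphi_\kappa$. By \eqref{eq:Sk}, $\varphi_{\kappa\kappa}\le\Gamma''$. Using \eqref{eq:sync} or \eqref{eq:refl}, and $g''\ge0$, we find
\[
Z\xi\cdot\xi\le C\E+2\dot\kappa\,\partial_V\varphi_\kappa+\dot\kappa^2\Gamma''+o(1)\le C\E-\frac1{4\Gamma''}+o(1).
\]
Now (ii) follows from \eqref{eq:Z}.
\end{proof}

\subsection{Gradient bounds for small perturbation solutions}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume that $j=1$. We may also assume $|s_0|\le1$: the conclusion is trivial for $s_0>1$, and the hypotheses are void for $s_0<-1$.

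Choose $t\in(0,1]$, depending only on $n$, $\Lambda_0$, and $\varepsilon$, such that $t\sum_i\beta_i(q_i)\le\varepsilon$ on $[-1,1]^n$. Let
\[
H(q)=q_1+t\sum_i\beta_i(q_i).
\]
Then $H(Dv)\le s_0-2\varepsilon$. Fix a point $x_0\in B_1$ at which $u$ is differentiable. Let $\rho\in(0,1)$ be small, with $C_0\sqrt\rho\le\varepsilon/4$, and put $\eta=\varepsilon\rho/4$. In \eqref{eq:Psi} take
\[
\kappa=1,\qquad m=s_0,\qquad g(h)=\varepsilon\rho^{-1/4}h^{5/4},\qquad\ell(x)=|x-x_0|^4 .
\]
We claim that $\Psi\le0$ for $x,y\in\overline{B_{1/2}(x_0)}$ and $0<h\le\rho$.

Suppose not. By \eqref{eq:coercive} and \eqref{eq:S},
\begin{equation}\label{eq:conf}
\Psi\le Ch-|x-y|_1-|x-x_0|^4 .
\end{equation}
So the supremum is attained with $h>0$, and for small $\rho$ both $x$ and $y$ are interior points. At $h=\rho$, \eqref{eq:HL} for $v$ and \eqref{eq:S} give
\[
\Psi\le2\eta-2\varepsilon\rho+C_0\rho^{3/2}+\varepsilon\rho<0 .
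\]
Thus $h<\rho$ at the maximum, and Lemma~\ref{lem:two} applies.

By \eqref{eq:conf}, $|D\ell(x)|\le Ch^{3/4}$. By \eqref{eq:level}, every $s$ with $|s-q_1|\le\mu$ satisfies
\[
|s-s_0|\le\mu+\varepsilon+\tfrac54\varepsilon+2C_0\mu\le3\varepsilon,
\]
and so $\theta_1(s)\ge\varepsilon$. In view of \eqref{eq:b2}, condition \eqref{eq:hyp} holds with an $R$ independent of $\rho$. Lemma~\ref{lem:two}(i) now gives
\[
\tfrac5{16}\,\varepsilon\rho^{-1/4}h^{-3/4}\le C(h^{-1/2}+1),
\]
which is false when $\rho$ is small. This proves the claim.

Taking $x=x_0$ and using \eqref{eq:S}, we see that $u$ satisfies \eqref{eq:HL} at $x_0$ with $m=s_0$. Hence $D_1u(x_0)\le H(Du(x_0))\le s_0$.
\end{proof}

\begin{corollary}\label{cor:conv}
Let $u^k\in\V(F^k,\theta^k,1)$ be normalized in $B_2$. Suppose that $\theta^k\to\theta$ and $u^k\to u$ uniformly, where all weights satisfy \ref{W} and \eqref{eq:normal}. If $a_j(D_ju)$ equals a constant $A$, then
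\[
\|a_j^k(D_ju^k)-A\|_{L^\infty(B_1)}\to0,
\]
where $a^k_j$ is defined from $\theta_j^k$ as in \eqref{eq:div}.
\end{corollary}

\begin{proof}
We have $D_ju\in[s_-,s_+]\coloneqq a_j^{-1}(A)$, and this set is $I_j$ or a point outside $I_j$. So $\theta_j(s_0)>0$ for all $s_0>s_+$ close to $s_+$. Fix such an $s_0$. By lower semicontinuity there is $\varepsilon>0$ such that $s_0-3\varepsilon\ge s_+$ and, for large $k$, $\theta^k_j\ge\varepsilon$ on $[s_0-3\varepsilon,s_0+3\varepsilon]$. Theorem~\ref{thm:small} with $v=u$ gives $D_ju^k\le s_0$ in $B_1$ for large $k$. The same argument for $-u^k$ gives the corresponding lower bound. Since $a_j^k\to a_j$ locally uniformly, the conclusion follows.
\end{proof}

\section{The model problem in the whole space}\label{sec:model}
Throughout this section $u$ is a normalized solution to \eqref{eq:model}, and Hamiltonians have no linear part:
\begin{equation}\label{eq:Ht}
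H(q)=\sum_jt_j\beta_j(q_j),\qquad0<t_j\le1 .
\end{equation}

\subsection{Improvement of the gradient bound}
If $H(Du)\le M$, then \eqref{eq:HL} holds with $m=M$. We show that a strict inequality at $h=1$ improves the bound on the gradient. It is essential that the radius $r$ below may be arbitrarily small.

\begin{lemma}\label{lem:improve}
For $r,\sigma\in(0,1)$ there is $\kappa_0>0$, depending only on $n$, $\lambda$, $\Lambda$, $\Lambda_0$, $\min_jt_j$, $r$, and $\sigma$, with the following property. If $H(Du)\le M$ in $\R^n$ and
\begin{equation}\label{eq:gap}
u(x)-u(y)\le H^*(x-y)+M-\sigma\quad\text{for all }x\in B_{2r},\ y\in\R^n,
\end{equation}
then $H(Du)\le M-\kappa_0$ in $B_r$.
\end{lemma}

\begin{proof}
Fix a point $x_0\in B_r$ at which $u$ is differentiable, and let $C_1=8C_0$. In \eqref{eq:Psi} take
\[
m=M,\qquad g(h)=C_1(h+h^{5/4}),\qquad\ell(x)=3C_1r^{-4}|x-x_0|^4 .
\]
For a large constant $A$ to be chosen, define
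\[
\Gamma(\kappa)=\frac1A\Big(\kappa\log\frac\kappa{\kappa_0}-\kappa+\kappa_0\Big),\qquad\kappa_0=\frac\sigma{3C_1}\,e^{-3C_1A-1}.
\]
Then $\Gamma\ge0$, $\Gamma(\kappa_0)=0$, and $\Gamma''=1/(A\kappa)$. We claim that
\[
\Psi-\Gamma(\kappa)\le0\quad\text{for }x\in\overline{B_r(x_0)},\ y\in\R^n,\ h,\kappa\in(0,1].
\]

Suppose not. By \eqref{eq:HL} and \eqref{eq:S},
\begin{equation}\label{eq:conf2}
\Psi\le\kappa\big(3C_1h-\ell(x)\big).
\end{equation}
By \eqref{eq:coercive}, $\Psi\to-\infty$ as $|y|\to\infty$, uniformly in the other variables. So the supremum is attained at a point with $h>0$ and $\kappa>0$. At this point \eqref{eq:conf2} gives
\[
|x-x_0|<rh^{1/4},\qquad\Gamma(\kappa)<3C_1\kappa .
\]
The second inequality implies $\kappa<\kappa_0e^{3C_1A+1}=\sigma/(3C_1)<1$. If $h=1$, then \eqref{eq:gap} would give $\Psi\le-\sigma+3C_1\kappa<0$. Hence the maximum is interior in all four variables.

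We have $|D\ell(x)|\le12C_1r^{-1}h^{3/4}$. By \eqref{eq:b2}, condition \eqref{eq:hyp} holds with $R=12C_1/r$. Also $\E\le C\kappa h^{-1/2}$, with $C$ independent of $A$. Lemma~\ref{lem:two}(i) gives $h^{-3/4}\le Ch^{-1/2}$, so $h\ge h_*$ for some $h_*>0$ independent of $A$. Lemma~\ref{lem:two}(ii) then gives
\[
A\kappa\le C\kappa h_*^{-1/2},
\]
which is false for large $A$. This proves the claim.

Taking $x=x_0$ and $\kappa=\kappa_0$, and using $g(h)\ge h$, we see that $u$ satisfies \eqref{eq:HL} at $x_0$ with $m=M-\kappa_0$. Hence $H(Du(x_0))\le M-\kappa_0$.
\end{proof}

\subsection{Blow-downs}
A \emph{blow-down} of $u$ is a locally uniform limit $\bar u$ of functions
\[
u_k(x)=\frac{u(R_kx)-u(0)}{R_k},\qquad R_k\to\infty .
\]
Blow-downs exist by the Arzel\`a--Ascoli theorem. Each is a normalized solution to \eqref{eq:model} with the same weights and some operator satisfying \ref{F}.

\begin{lemma}\label{lem:blow}
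Let $\bar u$ be a blow-down of $u$, let $H$ be as in \eqref{eq:Ht}, and let $M=\esssup_{\R^n}H(Du)$. Then there are a set $N\subset\{1,\dots,n\}$, possibly empty, and numbers $q_j\notin I_j$ for $j\in N$, such that
\[
\bar u(x)=\sum_{j\in N}q_jx_j\quad\text{on }\R^N,\qquad M\le\sum_{j\in N}t_j\beta_j(q_j).
\]
\end{lemma}

\begin{proof}
Inequality \eqref{eq:HL} with $m=M$ holds for every $u_k$, and hence for $\bar u$. We first show that for each $\rho>0$ there is $\nu_\rho\in\R^n$ with
\begin{equation}\label{eq:tight}
-\bar u(-\rho\nu_\rho)/\rho=H^*(\nu_\rho)+M .
\end{equation}
Since $\bar u(\rho\,\cdot)/\rho$ is also a blow-down, it is enough to treat $\rho=1$.

If no such $\nu_1$ exists, then $\bar u(0)-\bar u(-z)<H^*(z)+M$ for all $z$. By \eqref{eq:coercive} and the Lipschitz bound, $\bar u$ satisfies \eqref{eq:gap} for some $r\in(0,1)$ with a gap $2\sigma>0$. Using \eqref{eq:coercive} for large $|x-y|$ and uniform convergence otherwise, we see that $u_k$ satisfies \eqref{eq:gap} with gap $\sigma$ for large $k$. Lemma~\ref{lem:improve} gives $H(Du)\le M-\kappa_0$ in $B_{rR_k}$, with $\kappa_0$ independent of $k$. This contradicts the definition of $M$, and \eqref{eq:tight} follows.

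By \eqref{eq:coercive} the vectors $\nu_\rho$ are bounded, so $\nu_\rho\to\nu$ along some sequence $\rho\to\infty$. For $x\in\R^n$, apply \eqref{eq:HL} with $y=-\rho\nu_\rho$ and $h=\rho$. By \eqref{eq:tight},
\[
\bar u(x)\le\rho\big(H^*(\nu_\rho+x/\rho)-H^*(\nu_\rho)\big)\le q^\rho\cdot x\quad\text{for any }q^\rho\in\partial H^*(\nu_\rho+x/\rho).
\]
The map $\partial H^*$ is locally bounded and has closed graph. Hence $\bar u(x)\le\max_{q\in J}q\cdot x$, where $J=\partial H^*(\nu)$. By \eqref{eq:faces}, $J=\prod_jJ_j$, and each $J_j$ is $I_j$ or a point. The same argument for $-u(-x)$ gives a set $J'=\prod_jJ_j'$ of the same kind such that
\begin{equation}\label{eq:buse}
\min_{q\in J'}q\cdot x\le\bar u(x)\le\max_{q\in J}q\cdot x\quad\text{for all }x\in\R^n .
\end{equation}

Taking $x=\pm e_j$ in \eqref{eq:buse} shows that $J_j\cap J_j'\ne\emptyset$. So for each $j$, either $J_j=J_j'=\{q_j\}$ with $q_j\notin I_j$, or both sets lie in $I_j$. Let $N$ be the set of indices of the first kind. Then \eqref{eq:buse} gives the formula for $\bar u$ on $\R^N$, and $H=\sum_{j\in N}t_j\beta_j(q_j)$ on $J'$. Finally, by \eqref{eq:tight}, \eqref{eq:buse}, and Fenchel's inequality,
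\[
H^*(\nu_1)+M=-\bar u(-\nu_1)\le\max_{q\in J'}q\cdot\nu_1\le H^*(\nu_1)+\max_{J'}H .\qedhere
\]
\end{proof}

A direction in which the derivative stays in $I_j$ can be removed from the equation.

\begin{lemma}\label{lem:slice}
Let $n\ge2$ and suppose that $D_nu\in I_n$ almost everywhere. Then every slice $u(\cdot,s)$ solves \eqref{eq:model} in $\R^{n-1}$, with weights $\theta_1,\dots,\theta_{n-1}$ and operator $F'(X)=F(X\oplus0)$.
\end{lemma}

\begin{proof}
Let $\varphi(x')$ touch $u(\cdot,0)$ from above at $0$, strictly in a closed ball $B\subset\R^{n-1}$ centered at $0$. Set $m(s)=\max_B(u(\cdot,s)-\varphi)$. The difference quotients of $m$ lie in $I_n$.

We claim that every interval $(-1/k,1/k)$ contains a point $s_k$ at which $m$ is touched from above by a function $\psi_k\in C^2$ that is affine or has $\psi_k'(s_k)$ in the interior of $I_n$. There are three cases.
\begin{itemize}
\item If $m$ is not convex on the interval, an affine function touches it from above at an interior point.
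\item If $m$ is convex and $m'$ is an endpoint of $I_n$ almost everywhere, then $m$ is affine on a subinterval.
\item Otherwise $m$ is convex and $m'$ lies in the interior of $I_n$ on a set of positive measure. At a point of this set where $m$ is twice differentiable, a parabola touches $m$ from above.
\end{itemize}

Thus, for large $k$, $\varphi(x')+\psi_k(x_n)$ touches $u$ from above at a point $(x_k',s_k)$, and $x_k'\to0$. In all cases $\theta_n(\tau)^2\psi_k''(s_k)=0$ for $\tau$ near $\psi_k'(s_k)$. Hence $\overline{F'}(D\varphi,D^2\varphi)\ge0$ at $x_k'$, and by semicontinuity also at $0$. Contact from below and other slices are treated in the same way.
\end{proof}

\subsection{The Liouville theorem}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
We may assume that $u$ is normalized, and we argue by induction on $n\ge1$. Fix a blow-down $\bar u=\lim u_k$. It suffices to show that $\bar u$ has constant flux. Indeed, Corollary~\ref{cor:conv} then shows that the flux of $u$ differs from that constant by $o(1)$ in $B_{R_k}$.

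Let
\[
M_j=\esssup_{\R^n}\beta_j(D_ju),\qquad\mathcal A=\{j:M_j>0\}.
\]
For $j\notin\mathcal A$ we have $D_ju\in I_j$. Hence all difference quotients of $\bar u$ in the direction $e_j$ lie in $I_j$. In particular, every set $N$ produced by Lemma~\ref{lem:blow} is contained in $\mathcal A$.

\smallskip
\noindent(\textbf{Step 1}: Each axis in $\mathcal A$ is extremal.)
Fix $j\in\mathcal A$. Apply Lemma~\ref{lem:blow} with $t_j=1$ and $t_i=\varepsilon$ for $i\ne j$. The numbers $q_i$ are slopes of $\bar u$, so $|q_i|\le1$, and the indices $i\ne j$ contribute at most $C\varepsilon$. For small $\varepsilon$ we must therefore have $j\in N$ and $M_j\le\beta_j(q_j)+C\varepsilon$.

Thus $\bar u$ is linear on the $j$th axis, with a slope $q_j\notin I_j$ that does not depend on $\varepsilon$. Letting $\varepsilon\to0$ gives $\beta_j(D_ju)\le\beta_j(q_j)$. Put $\sigma_j=\sgn b_j(q_j)$. Since $\beta_j$ is strictly monotone on each side of $I_j$, we get $\sigma_j(D_ju-q_j)\le0$. Hence
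\begin{equation}\label{eq:mono}
\sigma_j(D_j\bar u-q_j)\le0\quad\text{for }j\in\mathcal A .
\end{equation}

\smallskip
\noindent(\textbf{Step 2}: $\bar u$ is linear on $\R^{\mathcal A}$.)
Apply Lemma~\ref{lem:blow} with all $t_i=1$, and let $H$, $M$, $N$ be the corresponding objects. The slopes given by the lemma are those of Step 1, because both are slopes of $\bar u$ on the axes.

Suppose that there is $j\in\mathcal A\setminus N$, and put $N'=N\cup\{j\}$. The function $w=\bar u-\sum_{i\in N'}q_ix_i$ vanishes on $\R^N$ and on the $j$th axis. By \eqref{eq:mono} it is nonincreasing in each direction $\sigma_ie_i$ with $i\in N'$. On the cone
\[
\mathcal C=\{x\in\R^{N'}:\ \sigma_ix_i\ge0\text{ for }i\in N,\ \ \sigma_jx_j\le0\}
\]
we therefore have
\[
0=w(x-x_je_j)\le w(x)\le w(x_je_j)=0 .
\]
Let $\nu=\sum_{i\in N'}b_i(q_i)e_i$. Then $H^*(\nu)=\sum_{i\in N'}(q_i\nu_i-\beta_i(q_i))$. The cone $\mathcal C$ has nonempty interior in $\R^{N'}$, so there are $x,y\in\mathcal C$ and $h>0$ with $x-y=h\nu$. For this pair, \eqref{eq:HL} for $\bar u$ gives
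\[
\sum_{i\in N'}\beta_i(q_i)\le M\le\sum_{i\in N}\beta_i(q_i).
\]
This is impossible because $\beta_j(q_j)>0$. Hence $N=\mathcal A$.

\smallskip
\noindent(\textbf{Step 3}: Conclusion.)
If $\mathcal A=\emptyset$, the flux of $\bar u$ is constant. If $\mathcal A=\{1,\dots,n\}$, then $\bar u$ is linear by Step 2. This settles the case $n=1$.

In the remaining case we may assume $n\notin\mathcal A$. By Lemma~\ref{lem:slice} and the induction hypothesis, each slice $\bar u(\cdot,s)$ has constant flux. So for $i\in\mathcal A$, the difference quotients of this slice in the direction $e_i$ lie in one level set $J$ of $a_i$. By Step 1 and the Lipschitz bound,
\[
\frac{\bar u(\tau e_i+se_n)-\bar u(se_n)}\tau\to q_i\quad\text{as }\tau\to\infty .
\]
Thus $q_i\in J$. As $q_i\notin I_i$, we get $J=\{q_i\}$. Therefore $D_i\bar u\equiv q_i$ for $i\in\mathcal A$, while $D_i\bar u\in I_i$ for $i\notin\mathcal A$. The flux of $\bar u$ is constant.
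\end{proof}

\section{Estimates for general solutions}\label{sec:general}
We now return to \eqref{eq:main}. Under blow-up the right-hand side disappears, and the limit solves the model problem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $L=1$. The weights in the given compact family are uniformly bounded on $[-2,2]$, so we may impose \eqref{eq:normal} with a common $\Lambda_0$.

Suppose that no modulus exists. Then there are $\varepsilon>0$, an index $j$, weights $\theta^k$ in the family, normalized solutions $u^k\in\V(F^k,\theta^k,K)$ in $B_1$, points $x_k\in B_{1/2}$, and radii $r_k\to0$ such that
\[
\osc_{B_{r_k}(x_k)}a_j^k(D_ju^k)\ge\varepsilon .
\]
The functions
\[
v^k(x)=\frac{u^k(x_k+r_kx)-u^k(x_k)}{r_k}
\]
are normalized solutions in $B_{1/(2r_k)}$ with right-hand side bounded by $r_kK$. Along a subsequence, the weights converge uniformly to some $\theta$ in the family, and the rescaled operators and the functions $v^k$ converge locally uniformly. The limit $v$ is a normalized solution to \eqref{eq:model}. By Theorem~\ref{thm:liouville}, $a_j(D_jv)$ is constant. Corollary~\ref{cor:conv} then gives $\osc_{B_1}a_j^k(D_jv^k)\to0$, a contradiction.

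Applying the estimate in smaller balls gives continuity in all of $B_1$.
\end{proof}

For power weights we subtract the tangent plane and rescale each variable according to the size of its own weight. The resulting equations stay in a compact family.

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Each $a_j$ is strictly increasing, so $u\in C^1(B_1)$ by Theorem~\ref{thm:main}. Let $\mathcal W$ be the family of all weights of the form
\[
\widetilde\theta_j(s)=|y_j+z_js|^{\gamma_j/2},\qquad z_j\ge0,\quad|y_j|+z_j=1 .
\]
These weights satisfy \ref{W}, and $\mathcal W$ is compact under uniform convergence on $[-2,2]$. By compactness, $|\widetilde a_j(\pm1/2)|$ is bounded below on $\mathcal W$ by a positive constant. Theorem~\ref{thm:main} therefore gives $r_0\in(0,1/2)$, depending only on $n$, $\lambda$, $\Lambda$, and the $\gamma_j$, with the following property. If $w\in\V(\widetilde F,\widetilde\theta,1)$ is normalized in $B_1$, with $\widetilde\theta\in\mathcal W$ and $Dw(0)=0$, then
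\begin{equation}\label{eq:half}
|D_jw|\le1/2\quad\text{in }B_{r_0}\text{ for all }j .
\end{equation}

Fix $x_0\in B_{1/2}$. Put $q=Du(x_0)$, $\gamma=\max_j\gamma_j$, $\rho=r_0/(4\sqrt n)$, and
\[
E_k=2^{-k}(3L+1)^{1+\gamma/2},\qquad m_k=\frac{\rho^k}{2\sqrt n+K}.
\]
Define $s_j^k>0$, $r_j^k$, and the boxes $Q_k$ by
\[
(|q_j|+s_j^k)^{\gamma_j/2}s_j^k=E_k,\qquad r_j^k=\frac{m_k}{s_j^k},\qquad Q_k=x_0+\prod_j(-r_j^k,r_j^k).
\]
From the first equation,
\begin{equation}\label{eq:s}
s_j^0\ge2L+1,\qquad\tfrac12s_j^k\le s_j^{k+1}\le s_j^k,\qquad s_j^k\le E_0\,2^{-k/(1+\gamma/2)} .
\end{equation}
In particular $Q_0\subset B_1$ and $r_j^{k+1}\le2\rho r_j^k$. We show by induction that
\begin{equation}\label{eq:ind}
|D_ju-q_j|\le s_j^k\quad\text{in }Q_k\text{ for all }j .
\end{equation}
For $k=0$ this follows from \eqref{eq:s}.

Assume \eqref{eq:ind} for some $k$. Let $T=\diag(r_1^k,\dots,r_n^k)$ and
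\[
w(x)=\frac{u(x_0+Tx)-u(x_0)-q\cdot Tx}{m_k}.
\]
Then $D_jw=(D_ju-q_j)/s_j^k$, so $w$ is normalized in $B_1$ and $Dw(0)=0$. Let $\widetilde\theta\in\mathcal W$ correspond to $(y_j,z_j)=(q_j,s_j^k)/(|q_j|+s_j^k)$. Then
\[
\frac{\theta_j(q_j+s_j^ks)}{r_j^k}=\frac{E_k}{m_k}\,\widetilde\theta_j(s),
\]
and the factor $E_k/m_k$ is the same for all $j$. Hence $w$ is a solution for the weights $\widetilde\theta$ and the operator
\[
\widetilde F(X)=m_kE_k^{-2}F(E_k^2m_k^{-1}X).
\]
Its right-hand side is bounded by $Km_k/E_k^2$, which is at most $1$ because $4\rho\le1$. Since $Q_{k+1}\subset x_0+TB_{r_0}$, \eqref{eq:half} and \eqref{eq:s} give \eqref{eq:ind} for $k+1$.

Finally, $Q_k$ contains the ball of radius $m_0\rho^k/E_0$ about $x_0$. So \eqref{eq:s} and \eqref{eq:ind} give the H\"older estimate, with $\alpha\in(0,1)$ defined by $\rho^\alpha=2^{-1/(1+\gamma/2)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
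In both cases $u$ is locally Lipschitz by Theorem~\ref{thm:lip}, and it is a viscosity solution by Lemma~\ref{lem:weak}.

For (i), the weights are
\[
\theta_j(s)=\sqrt{p-1}\,(|s|-\delta_j)^{(p-2)/2}\ \text{ for }|s|>\delta_j,\qquad\theta_j(s)=0\ \text{ otherwise}.
\]
They satisfy \ref{W} for every $p\ge2$, so Theorem~\ref{thm:main} applies in every ball compactly contained in $\Omega$. The function $(|D_ju|-\delta_j)_+\sgn D_ju$ is a continuous function of $a_j(D_ju)$.

For (ii), apply Theorem~\ref{thm:holder} with $\gamma_j=p_j-2$ and $F(X)=\sum_j(p_j-1)X_{jj}$.
\end{proof}

\begin{remark}[Arbitrary directions]
Let $\xi_1,\dots,\xi_m$ span $\R^n$, and let $a_1,\dots,a_m$ come from weights satisfying \ref{W}. Suppose that $u$ is a locally Lipschitz weak solution to
\[
\operatorname{div}\Big(\sum_{k=1}^ma_k(\xi_k\cdot Du)\,\xi_k\Big)=f\in L^\infty .
\]
Then $U(y)=u(\sum_ky_k\xi_k)$ is a locally Lipschitz weak solution to an equation of the form \eqref{eq:div} in $m$ variables. By Lemma~\ref{lem:weak} and Theorem~\ref{thm:main}, each $a_k(\xi_k\cdot Du)$ is continuous. The result thus covers any finite set of directions.
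\end{remark}

\end{document}
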